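\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exam}[thm]{Example}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\title{{\bf Hirota type equations for curve counting invariants on crepant resolutions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
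\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Calabi-Yau 3-fold which is projective and birational over an affine variety. We prove that the generating series of its Donaldson-Thomas curve counts satisfies explicit non-linear differential-difference equations. There is one equation, of degree $h^1(L)+2$, for each line bundle $L$ with $H^1(L^{-1})=0$ and $h^1(L)<\infty$. No torus action, quiver description or mirror is assumed. The proof applies the Joyce-Song identities to two dimensional sheaves. Combined with the multiple cover formula, the equations give recursions for Gopakumar-Vafa invariants of all genera.
\end{abstract}

\section{Introduction}
This paper proves non-linear relations among curve counting invariants of different degrees on Calabi-Yau 3-folds. They hold for the curve classes collapsed by an arbitrary projective birational contraction. The simplest of them is a bilinear equation of Hirota type. We obtain the relations by trading ideal sheaves of curves for two dimensional sheaves on thickenings of the exceptional divisors, and then crossing a wall.

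\subsection{Motivation}
The multiple cover formula for the generalized Donaldson-Thomas (DT) invariants of one dimensional sheaves is
\begin{align}\label{mult}
N_{n,\beta}=\sum_{k\ge 1,\ k|(n,\beta)}\frac{1}{k^2}N_{1,\beta/k}.
\end{align}
It was conjectured by Joyce-Song~\cite{JS}, and Toda~\cite{Tpar} introduced parabolic stable pairs in order to study it. As explained in~\cite[Section~4.1]{Tpar}, it holds exactly when the stable pair invariants $P_{n,\beta}$ of~\cite{PT} have the \textit{Gopakumar-Vafa (GV) form}
\begin{align}\label{GV}
\sum_{n,\beta}P_{n,\beta}(-q)^nt^{\beta}
=\exp\sum_{\beta>0,\ g\ge0,\ k\ge1}
\frac{(-1)^{g-1}n_{g,\beta}}{k}(q^{k/2}-q^{-k/2})^{2g-2}t^{k\beta},
\end{align}
with finitely many non-zero $n_{g,\beta}$ for each $\beta$. On projective Calabi-Yau 3-folds this is now known, by the works of Pardon~\cite{Par} and Ionel-Parker~\cite{IP}. (See~\cite[Theorem~C.2]{Kos}.) Cohomological refinements have been proved for some local surfaces~\cite{DHKSV}, \cite{Zhao}.

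The formula (\ref{GV}) leaves the numbers $n_{g,\beta}$ arbitrary, and the next problem is to find the equations which they obey. For crepant resolutions of singularities, string theory predicts non-linear equations, such as blowup equations~\cite{HSW} and equations of Painlev\'e type~\cite{BGM}, \cite{BGT}. Equations of this kind have mainly been proved through instanton moduli spaces or torus localization. Our aim is to produce non-linear equations from sheaf theory on an arbitrary crepant resolution.

\subsection{The tau series}
Throughout, $X$ is a smooth quasi-projective 3-fold over $\bC$ with $K_X\cong\oO_X$, and
\begin{align*}
f\colon X\to Y
\end{align*}
is a projective birational morphism onto a normal affine variety. Any birational contraction of a projective Calabi-Yau 3-fold has this form over an affine open subset. Let $\Lambda$ be the free abelian group on the compact prime divisors of $X$, and $N_1(X)$ the group of numerical classes of compact one cycles.

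Let $\Hilb_n(X,\beta)$ be the Hilbert scheme of compact subschemes $C\subset X$ with $\dim C\le1$, $[C]=\beta$ and $\chi(\oO_C)=n$. Let $I_{n,\beta}$ be its Euler characteristic weighted by the Behrend function~\cite{Beh}. We define $P_{n,\beta}$ by
\begin{align*}
\sum_{n,\beta}P_{n,\beta}q^nt^{\beta}
=\sum_{n,\beta}I_{n,\beta}q^nt^{\beta}\Big/\sum_nI_{n,0}q^n.
\end{align*}
These are the reduced DT invariants of~\cite{MNOP}, which the DT/PT correspondence~\cite{Br} identifies with stable pair invariants.

We call a line bundle $L$ on $X$ \textit{admissible} if
\begin{align*}
H^1(X,L^{-1})=0,\quad h:=\dim H^1(X,L)<\infty.
\end{align*}
If $Y$ has isolated singularities, then $L$ is admissible whenever $L^{-1}$ is $f$-nef, by the Kawamata-Viehweg vanishing theorem. Given $L$, we form the abelian group
\begin{align*}
\Gamma=\bZ[\oO_X]\oplus\bZ[L]\oplus\Gamma_c,
\end{align*}
where $\Gamma_c$ is the numerical Grothendieck group of compactly supported sheaves. We give $\Gamma$ the skew-symmetric form $\langle\ ,\ \rangle$ which equals the Euler pairing if one argument lies in $\Gamma_c$, and which satisfies
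\begin{align}\label{eps}
\langle[\oO_X],[L]\rangle=\epsilon:=\dim H^2(X,L)-\dim H^2(X,L^{-1}).
\end{align}
The symbols $x^v$ for $v\in\Gamma$ span a commutative Poisson algebra, with
\begin{align*}
x^vx^w=(-1)^{\langle v,w\rangle}x^{v+w},\quad
\{x^v,x^w\}=\langle v,w\rangle x^vx^w.
\end{align*}
For $A\in\{\oO_X,L\}$, $D\in\Lambda$ and $C\in\Hilb_n(X,\beta)$, the sheaf $A(D)\otimes I_C$ has a class $v_A(D,\beta,n)\in\Gamma$. We set
\begin{align}\label{tau}
\tau_A=\sum_{D\in\Lambda}\sum_{n,\beta}P_{n,\beta}\,x^{v_A(D,\beta,n)},\quad \tau=\tau_{\oO_X}.
\end{align}

\subsection{Main results}
For $j\in\bZ$, let $\Delta_j$ be the operator $\Delta_j(G)=\{\tau,G\}-j\tau G$.

\begin{thm}{\bf [Theorem~\ref{thm:main}]}\label{intro:main}
For every admissible line bundle $L$, we have
\begin{align}\label{main}
\Delta_0\Delta_1\cdots\Delta_h(\tau_L)=0.
\end{align}
\end{thm}

Each coefficient of (\ref{main}) is a homogeneous polynomial relation of degree $h+2$ among finitely many $P_{n,\beta}$. Apart from the integers $h$ and $\epsilon$, only intersection numbers enter into it. To write out the case $h=0$, we put, for $D\in\Lambda$,
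\begin{align*}
\epsilon(L+D)=\epsilon+\frac{L^2D}{2}+\frac{LD^2}{2}+\frac{D^3}{6}+\frac{c_2(X)D}{12}.
\end{align*}

\begin{cor}{\bf [Subsection~\ref{subsec:bil}]}\label{intro:bil}
Suppose that $H^1(X,L)=H^1(X,L^{-1})=0$. Then for all $A\in L+\Lambda$, $\beta\in N_1(X)$ and $m\in\frac12\bZ$, we have
\begin{align}\label{bil}
\sum(-1)^{e}\,e\,P_{n_1,\beta_1}P_{n_2,\beta_2}=0.
\end{align}
The sum is over $D\in\Lambda$ and $(n_1,\beta_1)$, $(n_2,\beta_2)$ such that
\begin{align*}
\beta_1+\beta_2-D(A+D)=\beta,\quad n_1+n_2+\tfrac12(A+2D)(\beta_1-\beta_2)=m,
\end{align*}
and $e=\epsilon(A+2D)-(A+2D)(\beta_1+\beta_2)-n_1+n_2$.
\end{cor}

The equations can be used as recursions. Let $\omega$ be an ample $\bR$-divisor. We say that $A\in L+\Lambda$ is \textit{reduced} if
\begin{align}\label{reduced}
\lvert A\cdot D\cdot\omega\rvert<-D^2\cdot\omega\quad\mbox{for all }0\neq D\in\Lambda.
\end{align}
Every coset $L+\Lambda$ has a reduced element.

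\begin{thm}{\bf [Theorem~\ref{thm:rec}]}\label{intro:rec}
Let $L$ be admissible and $A\in L+\Lambda$ be reduced. If $A\cdot\beta\neq0$, then (\ref{main}) determines the series $\sum_nP_{n,\beta}q^n$ from the invariants of smaller $\omega$-degree, up to at most $h+1$ constants. If $\lvert A\cdot\beta\rvert\ge h+2$, then the GV form (\ref{GV}) fixes these constants.
\end{thm}

In this range, therefore, the multiple cover formula supplies the boundary condition for the equations. For example on $X=K_{\bP^2}$, one bilinear equation together with (\ref{GV}) gives all $n_{g,d}$, with no initial data. (See Example~\ref{exam:P2}.)

We point out two limits of these results. They say nothing about the curve classes of a projective 3-fold which are not contracted. Also the equation is empty for $L=\oO_X$, so it is useful only if $X$ has a line bundle outside $\Lambda$.

\subsection{Relation to existing works}
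A sum of partition functions over a lattice, as in (\ref{tau}), is the dual partition function of Nekrasov-Okounkov~\cite{NO}. Bilinear difference equations for such sums were proposed in~\cite{BS}, \cite{BGT}, and for toric 3-folds in~\cite{BGM}. In~\cite{BGM} the refined series are also conjectured to behave as quantum cluster variables. The equation (\ref{bil}) has the shape of a semiclassical limit of their commutation relations. Blowup equations were proved for $\mathrm{SU}(N)$ gauge theories by Nakajima-Yoshioka~\cite{NY}, and conjectured for general local geometries in~\cite{HSW}. Unlike these, our equations involve only unrefined invariants, and they contain the derivative in $q$. Non-linear constraints on stable pair invariants coming from a spherical twist were found by Toda~\cite{TP2} for 3-folds containing $\bP^2$.

Several ideas of the proof come from elsewhere. Auxiliary pair spaces which are smooth over the stack of sheaves are the basic tool of~\cite{JS} and~\cite{Tpar}. Feyzbakhsh-Thomas~\cite{FT} replace ideal sheaves by two dimensional sheaves on projective 3-folds. Proposition~\ref{prop:ext} is a relative of the multiplication formula of Caldero-Keller~\cite{CK}, and the link between DT theory and cluster algebras is due to Kontsevich-Soibelman~\cite{KS} and Nagao~\cite{Nag}. Finally, the iteration leading to (\ref{main}) follows the pattern of the Serre relations in Hall algebras~\cite{Rin}.

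\subsection{Plan of the paper}
Section~\ref{sec:quot} expresses the curve counts through Quot schemes of two dimensional sheaves. Section~\ref{sec:wall} proves a wall-crossing formula for these Quot schemes and deduces Theorem~\ref{intro:main}. Section~\ref{sec:rec} combines it with the multiple cover formula, and contains examples.

\section{Curves and two dimensional sheaves}\label{sec:quot}
The Grauert-Riemenschneider theorem gives
\begin{align}\label{GR}
H^i(X,\oO_X)=0,\quad i>0.
\end{align}
The fibers of $f$ have dimension at most two, and only finitely many have dimension two. Hence on coherent sheaves the functor $H^3(X,-)$ is zero, and $H^2(X,-)$ is right exact with finite dimensional values. In particular (\ref{eps}) makes sense. We write $\hom$ and $\ext^i$ for dimensions.

\subsection{Compact divisors}
Let $S_1,\dots,S_r$ be the compact prime divisors of $X$. If $\omega$ is very ample, a general member of $\lvert\omega\rvert$ is a smooth surface on which $f$ is generically finite and contracts the curves cut out by the $S_i$. Therefore
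\begin{align}\label{neg}
-D^2\cdot\omega>0,\quad 0\neq D\in\Lambda_{\bR}.
\end{align}
By linearity this holds for all ample $\omega$. For a divisor class $A$, let $\overline{A}\in\Lambda_{\bR}$ be defined by $\overline{A}D\omega=AD\omega$ for all $D\in\Lambda$. If $A$ is chosen in its coset modulo $\Lambda$ so that $\overline{A}$ is shortest for (\ref{neg}), then $2\lvert AD\omega\rvert\le-D^2\omega$. So reduced elements exist.

\begin{lem}\label{lem:van}
There is $Z=\sum a_iS_i\in\Lambda$, with all $a_i>0$, having the following property. For any bounded family of coherent sheaves $E$ on $X$ and all $k\gg0$, we have $H^2(X,E(-kZ))=0$.
\end{lem}
\begin{proof}
Take $\omega$ integral. By (\ref{neg}) there is $Z\in\Lambda$ with $ZS_i\omega<0$ for all $i$. Write $Z=Z^+-Z^-$ with $Z^{\pm}$ effective and without common components. If $Z^-\neq0$, then $ZZ^-\omega\ge-(Z^-)^2\omega>0$, which is impossible. So $Z$ is effective, and $ZS_i\omega<0$ forces $a_i>0$.

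All the sheaves of the family are quotients of direct sums of one line bundle, so we may assume that $E$ is a line bundle. By right exactness and Nakayama's lemma, it suffices to treat the restrictions of $E$ to the finitely many two dimensional scheme theoretic fibers. Such a restriction is filtered by sheaves of dimension at most one and by $\oO_{S_i}$-modules. Using right exactness again, we are reduced to a line bundle $B$ on $S_i$. By Serre duality,
\begin{align*}
H^2(S_i,B(-kZ))^{\vee}\cong H^0(S_i,B^{-1}(S_i+kZ)).
\end{align*}
The line bundle on the right has negative $\omega$-degree for $k\gg0$, so it has no sections.
\end{proof}

\subsection{Classes and generating series}
The group $\Gamma_c$ is the Grothendieck group of compactly supported sheaves, modulo the classes which pair to zero with all vector bundles. By the Riemann-Roch theorem and (\ref{neg}), an element of $\Gamma_c$ is equivalent to the data of $\ch_1\in\Lambda$, $\ch_2\in N_1(X)_{\bQ}$ and $\chi$.

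If $A\in\{\oO_X,L\}$ and $D=D^+-D^-\in\Lambda$, we define
\begin{align*}
[A(D)]&=[A]+[A(D^+)|_{D^+}]-[A(D^+)|_{D^-}],\\
v_A(D,\beta,n)&=[A(D)]-[A(D)\otimes\oO_C].
\end{align*}
The form on $\Gamma$ is invariant under tensoring with $\oO_X(D)$. It is enough to check this on the pair $([\oO_X],[L])$ for $D$ effective. In that case
\begin{align*}
\langle[\oO_X(D)],[L(D)]\rangle-\epsilon=\chi(\oO_X,L(D)|_D)+\chi(\oO_D(D),L(D))=0,
\end{align*}
since the derived dual of $\oO_D(D)$ is $\oO_D[-1]$. By the Riemann-Roch theorem, $\langle[\oO_X],[L(D)]\rangle=\epsilon(L+D)$.

\begin{lem}\label{lem:fin}
Fix $v\in\Gamma$, and a lower bound for $n$ for each $\beta$. There are only finitely many decompositions
\begin{align}\label{dec}
v=v_L(D_0,\beta_0,n_0)+\sum_{i=1}^{l}v_{\oO_X}(D_i,\beta_i,n_i)
\end{align}
in which each $\beta_i$ is effective or zero and each $n_i$ obeys its bound.
\end{lem}
\begin{proof}
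The rank of $v$ determines $l$, and its $\ch_2$ determines
\begin{align*}
\sum_{i=0}^{l}\beta_i\omega-\frac12\sum_{i=0}^{l}D_i^2\omega-LD_0\omega.
\end{align*}
By (\ref{neg}), this bounds the $D_i$ and the degrees of the $\beta_i$, so there are finitely many choices for them. For each choice the sum of the $n_i$ is fixed.
\end{proof}

Hence every coefficient of (\ref{main}) is a finite sum. Let $\widehat{\tau}_A$, $\widehat{\tau}$ and $\widehat{\Delta}_j$ be defined with $I_{n,\beta}$ in place of $P_{n,\beta}$.

\begin{lem}\label{lem:red}
The equation (\ref{main}) is equivalent to $\widehat{\Delta}_0\cdots\widehat{\Delta}_h(\widehat{\tau}_L)=0$.
\end{lem}
\begin{proof}
Let $y=x^{-[\oO_p]}$ for a point $p\in X$, and $\mu=\sum_nI_{n,0}(-y)^n$. Then $\widehat{\tau}_A=\mu\tau_A$. Since $\langle v,[\oO_p]\rangle=\rk v$, the Leibniz rule gives
\begin{align*}
\{\mu^{\rk v}x^v,\mu^{\rk w}x^w\}=\mu^{\rk v+\rk w}\{x^v,x^w\}.
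\end{align*}
So the two expressions differ by the invertible factor $\mu^{h+2}$.
\end{proof}

\subsection{Quot schemes and Behrend functions}
Let $\mathfrak{M}$ be the stack of compactly supported coherent sheaves on $X$, and $\nu$ its Behrend function. We use the following identities.

\begin{thm}{\bf (Joyce-Song identities)}
For $Q_1,Q_2\in\mathfrak{M}$, we have
\begin{align}\label{JS1}
\nu(Q_1\oplus Q_2)=(-1)^{\chi(Q_1,Q_2)}\nu(Q_1)\nu(Q_2),
\end{align}
and, with $\nu$ evaluated on the middle terms of the extensions,
\begin{align}\notag
&\int_{\bP(\Ext^1(Q_2,Q_1))}\nu\,d\chi-\int_{\bP(\Ext^1(Q_1,Q_2))}\nu\,d\chi\\
\label{JS2}
&\qquad=\left(\ext^1(Q_2,Q_1)-\ext^1(Q_1,Q_2)\right)\nu(Q_1\oplus Q_2).
\end{align}
\end{thm}
For projective 3-folds this is~\cite[Theorem~5.11]{JS}. In our setting $\mathfrak{M}$ is the truncation of a $(-1)$-shifted symplectic stack by~\cite{BD}, and the identities for such stacks are proved in~\cite{Bu}, extending~\cite{THall}.

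For a vector bundle $E$ and $u\in\Gamma_c$, let $\Quot(E,u)$ be the scheme of compactly supported quotients $E\twoheadrightarrow Q$ with $[Q]=u$. It is open in a Quot scheme on a compactification of $X$, hence of finite type. We set
\begin{align*}
J(E,u)=\int_{\Quot(E,u)}\nu(Q)\,d\chi.
\end{align*}
If $E$ is a line bundle, the kernel of any such quotient is $E(-D)\otimes I_C$, with $D\in\Lambda$ effective and $C$ compact of dimension at most one.

\begin{lem}\label{lem:quot}
Let $E$ be a line bundle, $D\in\Lambda$ be effective, and $u$ be the class of $E/(E(-D)\otimes I_C)$ for $C\in\Hilb_n(X,\beta)$. Suppose that $H^2(X,I_C(-D))=0$ for all such $C$. Then
\begin{align*}
I_{n,\beta}=(-1)^{\chi(E,u)}J(E,u).
\end{align*}
\end{lem}
\begin{proof}
We may assume that $E=\oO_X$. We first show that $C\mapsto\oO_X/I_C(-D)$ is an isomorphism
\begin{align*}
\Hilb_n(X,\beta)\cong\Quot(\oO_X,u).
\end{align*}
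Let $\mathcal{I}$ be the kernel of a flat family of quotients of class $u$. By~\cite[Lemma~6.13]{Kol}, $\mathcal{I}^{\vee\vee}$ is a line bundle, and $\mathcal{I}$ is its product with the ideal of a flat family of subschemes of codimension at least two. The map $\mathcal{I}^{\vee\vee}\to\oO$ defines a flat deformation of the divisor $D$. As $D$ is exceptional and $Y$ is normal, we have $H^0(\oO_X(D))=H^0(\oO_X)$. Then (\ref{GR}) gives $H^0(\oO_D(D))=0$, so the deformation is trivial. This constructs the inverse morphism.

For $Q=\oO_X/I_C(-D)$, the assumption and (\ref{GR}) give $H^i(X,Q)=0$ for $i>0$. Hence the forgetful morphism $\Quot(\oO_X,u)\to\mathfrak{M}$ is smooth of relative dimension $\chi(Q)$. The Behrend function of $\Quot(\oO_X,u)$ is therefore $(-1)^{\chi(Q)}\nu(Q)$.
\end{proof}

\section{Wall-crossing formula}\label{sec:wall}
\subsection{Quot schemes of extensions}
Let $A$, $B$ be vector bundles on $X$ with $\Ext^1(A,B)=0$. Let $V$ be a finite dimensional vector space with a linear surjection $V\to\Ext^1(B,A)$. This map defines an extension
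\begin{align}\label{univ}
0\to A\to U\to V\otimes B\to0.
\end{align}
For $\xi\in V$, let $E_{\xi}$ be its pull-back along $\xi\otimes1\colon B\to V\otimes B$.

\begin{prop}\label{prop:ext}
Let $u\in\Gamma_c$. Suppose that
\begin{align}\label{ass}
\Ext^2(B,A')=\Ext^2(A,B')=0
\end{align}
for all subsheaves $A'\subset A$, $B'\subset B$ whose quotients are compactly supported and have total class $u$. Then
\begin{align*}
\int_{\xi\in\bP(V)}J(E_{\xi},u)\,d\chi
=\sum_{u_1+u_2=u}(-1)^{\chi(u_1,u_2)}d(u_1,u_2)J(A,u_1)J(B,u_2),
\end{align*}
where
\begin{align*}
d(u_1,u_2)={}&\dim V-\ext^2(B,A)+\ext^2(A,B)\\
&+\chi(B,u_1)-\chi(A,u_2)-\chi(u_2,u_1).
\end{align*}
\end{prop}
\begin{proof}
\textit{Step 1.} Fix $A'$, $B'$ as in the statement. Put $Q_1=A/A'$, $Q_2=B/B'$ and $\nu_0=\nu(Q_1\oplus Q_2)$. Let $P$ be the vector space of pairs
\begin{align*}
(\xi,\phi),\quad \xi\in V,\quad\phi\colon B'\to U/A',
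\end{align*}
such that $\phi$ lifts $(\xi\otimes1)|_{B'}$. Such a pair is the same thing as $\xi$ together with a subsheaf $E\subset E_{\xi}$ which meets $A$ in $A'$ and has image $B'$ in $B$. The quotient $E_{\xi}/E$ is an extension of $Q_2$ by $Q_1$, which gives a map
\begin{align*}
\delta\colon P\to\Ext^1(Q_2,Q_1).
\end{align*}
This map is linear. Indeed $(\xi,\phi)$ is a chain map from $(B'\to B)\simeq Q_2$ to $(U/A'\to V\otimes B)\simeq Q_1[1]$, and up to a fixed sign $\delta(\xi,\phi)$ is its class.

Let $\widetilde{P}$ be defined like $P$, with $B$ in place of $B'$. By (\ref{ass}), the map $V\to\Ext^1(B,Q_1)$ is surjective, so we have an exact sequence
\begin{align*}
0\to\Hom(B,Q_1)\to\widetilde{P}\to V\to\Ext^1(B,Q_1)\to0.
\end{align*}
Restriction to $B'$ gives another exact sequence,
\begin{align*}
0\to\Hom(Q_2,Q_1)\to\widetilde{P}\to P\stackrel{\delta}{\to}\Ext^1(Q_2,Q_1)\to0.
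\end{align*}
Exactness at $P$ says that $E_{\xi}/E$ splits if and only if $\phi$ extends to $B$. For the surjectivity of $\delta$, pull an extension of $Q_2$ by $Q_1$ back to $B$. The result is $E_{\xi}/A'$ for some $\xi$, and its canonical splitting over $B'$ provides $\phi$.

By (\ref{ass}) we also have $\ext^2(B,Q_1)=\ext^2(B,A)$, and $\Ext^3(B,Q_1)=0$. Hence
\begin{align*}
\dim\ker\delta=\dim V+\chi(B,Q_1)-\ext^2(B,A)-\hom(Q_2,Q_1).
\end{align*}
The complement of $\bP(\ker\delta)$ in $\bP(P)$ is an affine space bundle over the projective space $\bP(\Ext^1(Q_2,Q_1))$. Therefore
\begin{align}\label{intP}
\int_{\bP(P)}\nu\,d\chi=(\dim\ker\delta)\nu_0+\int_{\bP(\Ext^1(Q_2,Q_1))}\nu\,d\chi.
\end{align}
Since $\Ext^1(A,B)=0$, the same argument applies with $A$, $B$ exchanged and $V$ replaced by zero. The space corresponding to $P$ is then $P'=\Hom(A',Q_2)$. We subtract the two versions of (\ref{intP}), and use (\ref{JS2}) and Serre duality for $Q_1$, $Q_2$. The result is
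\begin{align}\label{diff}
\int_{\bP(P)}\nu\,d\chi-\int_{\bP(P')}\nu\,d\chi=d([Q_1],[Q_2])\,\nu_0.
\end{align}

\textit{Step 2.} Let $\mathcal{Q}\to V$ be the relative Quot scheme with fibers $\Quot(E_{\xi},u)$. Scalar multiplication on $U$ gives isomorphisms $E_{\xi}\cong E_{\lambda\xi}$, hence a $\bC^{\ast}$-action on $\mathcal{Q}$ which preserves $\nu$. The constructible map
\begin{align*}
\mathcal{Q}\to\mathcal{F}:=\coprod_{u_1+u_2=u}\Quot(A,u_1)\times\Quot(B,u_2),\quad E\mapsto(A',B'),
\end{align*}
has the spaces $P$ as its fibers, and $\bC^{\ast}$ acts on them by scalars. So $\mathcal{F}$ is the fixed locus, and the action on its complement is free. Separating the orbits with $\xi\neq0$ from those with $\xi=0$, we obtain
\begin{align*}
\int_{\mathcal{F}}\int_{\bP(P)}\nu
=\int_{\bP(V)}J(E_{\xi},u)+\int_{(\Quot(A\oplus B,u)\setminus\mathcal{F})/\bC^{\ast}}\nu.
\end{align*}
On $\Quot(A\oplus B,u)$, scaling $A$ and scaling $B$ are mutually inverse actions, so they have the same orbits. Hence the last term equals $\int_{\mathcal{F}}\int_{\bP(P')}\nu$. The proposition follows by integrating (\ref{diff}) over $\mathcal{F}$ and applying (\ref{JS1}).
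\end{proof}

\subsection{Proof of the equations}
\begin{thm}\label{thm:main}
The equation (\ref{main}) holds for every admissible line bundle $L$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:red}, we may work with $\widehat{\tau}$ and $\widehat{\tau}_L$. We fix a class $v\in[L]+(h+1)[\oO_X]+\Gamma_c$ and show that the coefficient of $x^v$ vanishes.

\textit{Step 1.} Consider the decompositions (\ref{dec}) of $v$ for which all $\Hilb_{n_i}(X,\beta_i)$ are non-empty. We say that a sheaf $L(D)\otimes I_C$ or $\oO_X(D)\otimes I_C$ \textit{occurs} if its class is a summand of such a decomposition. By Lemma~\ref{lem:fin}, the sheaves which occur form a bounded family. We take $k\gg0$ and set
\begin{align*}
M=L(kZ),\quad N=\oO_X(kZ).
\end{align*}
By Lemma~\ref{lem:van}, we may assume that each sheaf $E$ which occurs has $kZ-D$ effective, and satisfies
\begin{align}\label{van}
\Ext^2(M,E)=\Ext^2(N,E)=0.
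\end{align}

Let $V=\Ext^1(N,M)=H^1(X,L)$, and let $U$ be the universal extension of $V\otimes N$ by $M$. For a subspace $W\subset V$ of dimension $j$, let $M_W\subset U$ be the preimage of $W\otimes N$. Its class is $m_j=[M]+j[N]\in\Gamma$. For $w\in m_j+\Gamma_c$, we put $u=m_j-w$ and
\begin{align*}
G_j(w)=(-1)^{\chi(m_j,u)}\int_{W\in\Gr(j,V)}J(M_W,u)\,d\chi.
\end{align*}
We say that $w$ is \textit{relevant} if $v-w$ is a sum of the classes of $h+1-j$ sheaves of the form $\oO_X(D)\otimes I_C$.

Let $\widehat{\tau}(w)$ and $\widehat{\tau}_L(w)$ denote the coefficients of $x^w$. By (\ref{van}) and Lemma~\ref{lem:quot}, we have
\begin{align}\label{G0}
G_0(w)=\widehat{\tau}_L(w)
\end{align}
for relevant $w$. In the same way, if $w_2=[N]-u_2$ is the class of a sheaf which occurs, then
\begin{align}\label{Nw}
(-1)^{\chi(N,u_2)}J(N,u_2)=\widehat{\tau}(w_2).
\end{align}

\textit{Step 2.} Let $0\le j\le h$, let $w\in m_{j+1}+\Gamma_c$ be relevant, and let $W\in\Gr(j,V)$. We check the assumptions of Proposition~\ref{prop:ext} for
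\begin{align*}
A=M_W,\quad B=N,\quad u=m_{j+1}-w,
\end{align*}
and the vector space $V/W$. By (\ref{GR}) and the admissibility of $L$, we have $\Ext^1(M_W,N)=0$. By (\ref{GR}), the natural map $V/W\to\Ext^1(N,M_W)$ is surjective. The extension attached to a line $W'/W$ is $M_{W'}$.

Let $A'\subset M_W$ and $B'\subset N$ be as in the proposition. Filter $M_W$ with graded pieces $M,N,\dots,N$, and give $A'$ the induced filtration. Its graded pieces and $B'$ are subsheaves of $M$ or $N$ with compactly supported quotients, and their classes add up to $w$. As $w$ is relevant, they all occur. So (\ref{ass}) follows from (\ref{van}).

Now put $w_1=m_j-u_1$ and $w_2=[N]-u_2$. Since $\langle[N],m_j\rangle=\epsilon$, we have
\begin{align*}
\langle w_2,w_1\rangle=\epsilon-\chi(N,u_1)+\chi(M_W,u_2)+\chi(u_2,u_1).
\end{align*}
Also (\ref{GR}) gives $\ext^2(N,M_W)-\ext^2(M_W,N)=\epsilon$. It follows that
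\begin{align*}
d(u_1,u_2)=(h-j)-\langle w_2,w_1\rangle,
\end{align*}
and that, modulo two,
\begin{align*}
\chi(m_{j+1},u)+\chi(u_1,u_2)\equiv\chi(m_j,u_1)+\chi(N,u_2)+\langle w_2,w_1\rangle+\epsilon.
\end{align*}

We integrate the formula of Proposition~\ref{prop:ext} over $W\in\Gr(j,V)$. Each $W'\in\Gr(j+1,V)$ is then counted $\chi(\bP^j)=j+1$ times. Using (\ref{Nw}), we find that $(-1)^{\epsilon+1}(j+1)G_{j+1}(w)$ is equal to
\begin{align*}
\sum_{w_1+w_2=w}(-1)^{\langle w_2,w_1\rangle}
\big(\langle w_2,w_1\rangle-(h-j)\big)\,\widehat{\tau}(w_2)\,G_j(w_1).
\end{align*}
This is the rule by which $\widehat{\Delta}_{h-j}$ acts on coefficients. Every $w_1$ which contributes is again relevant.

\textit{Step 3.} Starting from (\ref{G0}), induction on $j$ shows that the coefficient of $x^v$ in $\widehat{\Delta}_0\cdots\widehat{\Delta}_h(\widehat{\tau}_L)$ is $\pm(h+1)!\,G_{h+1}(v)$. This is zero, because $\Gr(h+1,V)$ is empty.
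\end{proof}

\begin{rmk}
The same proof with $\nu$ replaced by $1$ gives (\ref{main}) for the ordinary Euler characteristics of the Hilbert schemes, with the product $x^vx^w=x^{v+w}$.
\end{rmk}

\subsection{The bilinear case}\label{subsec:bil}
We deduce Corollary~\ref{intro:bil}. For $h=0$, the equation is $\{\tau,\tau_L\}=0$. Its terms of total first Chern class $A$ come from pairs
\begin{align*}
E_1=A(D)\otimes I_{C_1},\quad E_2=\oO_X(-D)\otimes I_{C_2}.
\end{align*}
The Chern character of the compactly supported class $[E_1]+[E_2]-[A]-[\oO_X]$, multiplied by $e^{-A/2}$, is
\begin{align*}
\Big(0,\ 0,\ D(A+D)-\beta_1-\beta_2,\ -n_1-n_2-\tfrac12(A+2D)(\beta_1-\beta_2)\Big).
\end{align*}
So fixing the total class amounts to fixing $\beta$ and $m$. By the invariance of the form under tensoring with $\oO_X(D)$, we have
\begin{align*}
\langle[E_2],[E_1]\rangle=\epsilon(A+2D)-\big(n_1+(A+2D)\beta_1\big)+\big(n_2-(A+2D)\beta_2\big)=e.
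\end{align*}
This proves (\ref{bil}). Here are two general sources of line bundles with $h=0$.

\begin{exam}
Let $G\subset\mathrm{SL}(3,\bC)$ be any finite subgroup and $X$ the $G$-Hilbert scheme. By~\cite{BKR}, there are no higher Ext groups between the tautological bundles. So (\ref{bil}) holds for the line bundle attached to each character $G\to\bC^{\ast}$.
\end{exam}

\begin{exam}
Suppose that $Y$ has a unique singular point $p$, and that $-Z'$ is $f$-ample for some $Z'\in\Lambda$. Let $L_0$ be any line bundle, and $L=L_0(kZ')$ with $k\gg0$. Serre vanishing gives $H^i(X,L^{-1})=0$ for $i>0$, so $L$ is admissible. By duality, the first cohomology of $L$ with supports in $f^{-1}(p)$ vanishes. Hence $H^1(X,L)$ injects into
\begin{align*}
H^1(X\setminus f^{-1}(p),L)=H^2_p\big(Y,(f_{\ast}L_0)^{\vee\vee}\big).
\end{align*}
Thus every Weil divisor class on $Y$ gives an equation (\ref{main}), and every rank one maximal Cohen-Macaulay module gives a bilinear one.
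\end{exam}

\section{Multiple cover formula and reconstruction}\label{sec:rec}
\subsection{The recursion}
We consider collections of rational numbers $P_{n,\beta}$, indexed by $n\in\bZ$ and by effective or zero classes $\beta$. We require that $P_{n,\beta}=0$ for $n\ll0$, and that $\sum_nP_{n,0}q^n=1$. Such a collection is a \textit{solution} for $L$ if the associated series (\ref{tau}) satisfy (\ref{main}).

\begin{thm}\label{thm:rec}
Let $L$ be admissible, $A\in L+\Lambda$ be reduced, and $b=A\cdot\beta$. Let $P'$ and $P''$ be solutions for $L$ which agree in all classes of degree less than $\omega\cdot\beta$.

(i) If $b\neq0$, then the sequence $(P'_{n,\beta}-P''_{n,\beta})_n$ lies in a vector space of dimension at most $h+1$, which depends only on $b$, $h$ and $\epsilon(A)$.

(ii) If $\lvert b\rvert\ge h+2$ and both solutions have the GV form (\ref{GV}), then $P'_{n,\beta}=P''_{n,\beta}$ for all $n$.
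\end{thm}
\begin{proof}
Let $\gamma_m\in\Gamma_c$ be the class of a one dimensional sheaf with cycle class $\beta$ and Euler characteristic $m$. We look at the coefficient of (\ref{main}) at the class
\begin{align*}
[A]+(h+1)[\oO_X]-\gamma_m.
\end{align*}
Its terms are indexed by classes of sheaves $A(D_0)\otimes I_{C_0}$ and $\oO_X(D_i)\otimes I_{C_i}$ for $1\le i\le h+1$, subject to
\begin{align*}
\sum_{i\ge0}D_i=0,\quad \sum_{i\ge0}\beta_i-AD_0-\frac12\sum_{i\ge0}D_i^2=\beta.
\end{align*}
If some $D_i$ is non-zero, then (\ref{reduced}) gives
\begin{align*}
AD_0\omega=\frac12\Big(AD_0\omega-\sum_{i\ge1}AD_i\omega\Big)<-\frac12\sum_{i\ge0}D_i^2\omega,
\end{align*}
so all the $\beta_i$ have smaller degree than $\beta$. Hence the invariants of class $\beta$ appear only in the terms where all $D_i$ vanish and exactly one $\beta_i$ is non-zero.

To compute these terms, put $p_m=(-1)^mP_{m,\beta}$ and $y_m=x^{-\gamma_m}$. We must take the part of (\ref{main}) linear in the $y_m$, after substituting
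\begin{align*}
\tau=x^{[\oO_X]}\Big(1+\sum_mp_my_m\Big),\quad
\tau_L=x^{[A]}\Big(1+\sum_mp_{m-b}y_m\Big).
\end{align*}
The derivation $\partial=\tau^{-1}\{\tau,-\}$ kills $\tau$. So the left hand side of (\ref{main}) is
\begin{align*}
\tau^{h+1}R(\partial)\tau_L,\quad R(s)=s(s-1)\cdots(s-h).
\end{align*}
Let $c=\epsilon(A)$. We have $\langle[\oO_X],\gamma_m\rangle=m$ and $\langle[A],\gamma_m\rangle=m-b$. Therefore, to first order,
\begin{align*}
\partial x^{[A]}=x^{[A]}\Big(c+\sum_m(m-b)p_my_m\Big),\quad
\partial(x^{[A]}y_m)=(c-m)x^{[A]}y_m.
\end{align*}
The coefficient of (\ref{main}) at $[A]+(h+1)[\oO_X]$ has a single term, and gives $R(c)=0$. Thus $0\le c\le h$, and the coefficient of $x^{[A]}y_m$ in $R(\partial)\tau_L$ is
\begin{align*}
\frac{R(c-m)}{m}\big(m\,p_{m-b}-(m-b)p_m\big).
\end{align*}
The first factor is a polynomial in $m$. Its roots are the $h$ non-zero elements of the set $T=\{c-h,\dots,c\}$.

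Consequently $\delta_m=(-1)^m(P'_{m,\beta}-P''_{m,\beta})$ satisfies
\begin{align}\label{lin}
m\,\delta_{m-b}=(m-b)\delta_m,\quad m\in\bZ\setminus(T\setminus\{0\}),
\end{align}
and $\delta_m=0$ for $m\ll0$. For $b\neq0$, the relation (\ref{lin}) determines the term with the larger index from the other one, unless the larger index is $\lvert b\rvert$. As only $h$ relations are missing, this proves (i).

For (ii), the GV form shows that $\delta_m=\kappa m$ for $m\gg0$, where $-\kappa$ is the difference of the two values of $n_{0,\beta}$. Since $\lvert b\rvert\ge h+2$, some residue class modulo $b$ avoids $T$. On that class $\delta_m/m$ is constant by (\ref{lin}), hence zero. So $\kappa=0$, and $\delta_m=0$ for $\lvert m\rvert\gg0$.

Every residue class meets $T$ at most once. On a non-zero class, $\delta_m/m$ is therefore constant on each of two half lines which cover the class, so it vanishes. On the zero class, the same reasoning gives $\delta_m=0$ for $m\neq0$. Finally (\ref{lin}) for $m=0$ gives $\delta_0=0$.
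\end{proof}

\begin{cor}
Suppose that $Y$ has isolated singularities. Let $\Theta$ be the subspace of $N^1(X)_{\bR}$ spanned by the reduced elements of the cosets $L+\Lambda$ with $L$ admissible. Then $\Theta+\Lambda_{\bR}=N^1(X)_{\bR}$, and there is a constant $\rho$ with the following property. A collection of GV form which is a solution for all admissible $L$ is determined by its values on the classes within distance $\rho$ of $\Theta^{\perp}\subset N_1(X)_{\bR}$. In particular if $\Theta=N^1(X)_{\bR}$, it is determined by the GV invariants of finitely many classes.
\end{cor}
\begin{proof}
Anti-ample line bundles are admissible and span $N^1(X)_{\bR}$, which gives the first assertion. Choose a basis $A_i$ of $\Theta$ consisting of reduced elements, with corresponding integers $h_i$. By Theorem~\ref{thm:rec} (ii) and induction on the degree, only the classes with $\lvert A_i\cdot\beta\rvert\le h_i+1$ for all $i$ are needed.
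\end{proof}

For instance, $\Theta=N^1(X)_{\bR}$ if $X=K_S$ for a del Pezzo surface $S$ and $\omega$ is very general. Indeed every coset modulo $\Lambda=\bZ K_S$ contains an admissible line bundle, and every non-zero coset contains two consecutive reduced elements.

\subsection{Examples}
\begin{exam}\label{exam:P2}
Let $X=K_{\bP^2}$ and $A=L=\oO(2)$. Then $h=\epsilon=0$, $A$ is reduced, and $A\cdot\beta\ge2$ for all $\beta>0$. By Theorem~\ref{thm:rec}, the equation (\ref{bil}) has at most one solution of GV form.

Write $A+2D=\oO(a)$, so that $a\equiv2$ modulo $6$. Then $-D(A+D)$ has degree $(a^2-4)/12$, and
\begin{align*}
\epsilon(\oO(a))=-(a-2)(a+1)^2/18.
\end{align*}
Below degree five, only $a=2$ and $a=-4$ contribute. Let $F(q,t)$ be the series (\ref{GV}), and $s_j=q^j+q^{-j}$. We sum (\ref{bil}) against $q^mt^{\beta}$ and divide by $F(q,qt)F(q,q^{-1}t)$. The coefficient of $t^d$ takes the form $\sum_gn_{g,d}\,\theta_{g,d}=r_d$, where $r_d$ is computed from lower degrees. The $\theta_{g,d}$ are Laurent polynomials in $q$, among them
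\begin{align*}
\theta_{0,1}=1,\quad\theta_{0,2}=4+3s_1,\quad\theta_{0,3}=9+8s_1+5s_2,\quad\theta_{1,3}=-6s_3.
\end{align*}
One finds successively
\begin{align*}
r_1=3,\quad r_2=-24-18s_1,\quad r_3=243+216s_1+135s_2+60s_3.
\end{align*}
The equations are overdetermined. Their solution is
\begin{align*}
n_{0,1}=3,\quad n_{0,2}=-6,\quad n_{0,3}=27,\quad n_{1,3}=-10,
\end{align*}
with all other $n_{g,d}$ for $d\le3$ equal to zero. These are the known values~\cite{KKV}.
\end{exam}

\begin{exam}
Let $X$ be the total space of $\oO(-1)^{\oplus2}$ over $C=\bP^1$, and $L=\oO(-l)$ with $l\ge1$. Then $\Lambda=0$, $\epsilon=0$ and $h=(l^3-l)/6$. With $y_m=x^{-[\oO_C(m-1)]}$, the known DT series of $X$ gives
\begin{align*}
\tau=x^{[\oO_X]}\prod_{m>0}(1-y_m)^m,\quad
\tau_L=\Phi\cdot x^{[L]}\prod_{m\ge0}(1-y_m)^{m+l},
\end{align*}
where $\Phi=\prod_{j=1}^{l-1}(1-y_{-j})^{l-j}$. Up to a sign of the variable, each $1-y_m$ is the series of parabolic stable pairs of slope $m$ computed in~\cite[Section~4.5]{Tpar}.

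The derivation $\partial=\tau^{-1}\{\tau,-\}$ kills $\tau_L/\Phi$, and $\partial y_{-j}=jy_{-j}$. So $\tau_L$ is a finite sum of eigenvectors of $\partial$. Their smallest eigenvalue is $0$, and their largest is $\sum_jj(l-j)=h$. This confirms (\ref{main}) in this case, and shows that neither $\Delta_0$ nor $\Delta_h$ can be omitted in general.
\end{exam}

\end{document}
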